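# Bernstein–Szegő asymptotics and wave operators for Hilbert–Schmidt perturbations of the free Jacobi matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yafaev obtained Bernstein–Szegő asymptotics and stationary formulas for the wave operators for trace class perturbations of the free Jacobi matrix. We treat Hilbert–Schmidt perturbations. The asymptotics hold almost everywhere if the perturbation is square summable with weight $\log n$, and this weight is optimal. For every Hilbert–Schmidt Jacobi perturbation, modified wave operators exist, are complete and have a stationary representation. The modifier contains an explicit quadratic term, which cannot be omitted: ordinary wave operators can fail to exist even in the Szegő class.

## 1. Introduction

Let $Je_n=a_{n-1}e_{n-1}+b_ne_n+a_ne_{n+1}$ on $\ell^2(\mathbb Z_+)$, where $a_n>0$, $b_n\in\mathbb R$ and $e_{-1}=0$. Let $J_0$ correspond to $a_n=1$, $b_n=0$. (The operator $H$ of [Y] is $J/2$.) Put
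$$c_n=a_n^2-1,\qquad v_n=|b_n|+|c_n|.$$
Then $J-J_0$ is trace class iff $v\in\ell^1$, and Hilbert–Schmidt iff $v\in\ell^2$.

Let $P_n$ be the orthonormal polynomials of $J$, and let $w$ be the density of the absolutely continuous part of the spectral measure of $e_0$. If $v\in\ell^2$, then $w>0$ a.e. on $(-2,2)$ [KS]. For $\theta\in(0,\pi)$ write $z=e^{i\theta}$ and
$$A(\theta)=\big(\pi w(2\cos\theta)\sin\theta\big)^{-1/2},\qquad \Lambda_n(\theta)=\frac1{2\sin\theta}\sum_{k<n}(b_k+c_k\cos\theta).$$
We study the formula
$$P_n(2\cos\theta)=A(\theta)\sin\big((n+1)\theta+\Lambda_n(\theta)+\eta_0(\theta)\big)+o(1).\tag{1.1}$$
If $\sum b_n$ and $\sum c_n$ converge, $\Lambda_n$ can be absorbed into $\eta_0$, and (1.1) is the classical Bernstein–Szegő formula.

Define $\mathcal F_0,\mathcal F:\ell^2\to L^2(0,\pi)$ by
$$\mathcal F_0e_n=\sqrt{2/\pi}\,\sin(n+1)\theta,\qquad \mathcal Fe_n=\sqrt{2/\pi}\,P_n(2\cos\theta)/A(\theta).$$
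They carry $J_0$ and $J$ to multiplication by $2\cos\theta$. The operator $\mathcal F_0$ is unitary, and for $v\in\ell^2$ the operator $\mathcal F^*$ is an isometry onto the absolutely continuous subspace of $J$.

For functions $X_n(\theta)$ and an integer-valued function $\nu(\theta)$, we write $X_\nu$ for $\theta\mapsto X_{\nu(\theta)}(\theta)$. Let $\nu_t(\theta)=\lfloor 2t\sin\theta\rfloor$. For real phases $\Psi=(\Psi_n)$ put
$$W_\pm[\Psi]=\operatorname*{s-lim}_{t\to+\infty}e^{\pm itJ}e^{\mp itJ_0}\,\mathcal F_0^*e^{\mp i\Psi_{\nu_t}}\mathcal F_0 .$$
Thus $W_\pm[0]$ are the ordinary wave operators, and $W_\pm[\Lambda]$ are the usual first-order modified ones. They are *complete* if their range is the absolutely continuous subspace of $J$.

### Previous results

* Yafaev [Y] proved, for $v\in\ell^1$, that (1.1) holds locally uniformly, and gave stationary formulas for $W_\pm[0]$. Coefficients of bounded variation, a hypothesis of a different kind, are treated in [Y2].
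* Christ and Kiselev [CK1, CK2] obtained a.e. asymptotics and modified wave operators for Schrödinger operators with $L^p$ potentials, $p<2$. See [KK] for discrete stationary results.
* On the unit circle, with Verblunsky coefficients $\gamma_n$, the best coefficient conditions I know for a.e. Szegő asymptotics come from the theorems of Menshov and Rademacher; see [BN, §1.4] and [D]. Either of the following suffices:
$$\sum|\gamma_n|^2\log^2n<\infty,\qquad \sum|\gamma_n|^2\Big(\log\frac1{|\gamma_n|}\Big)^2\Big(\log\log\frac1{|\gamma_n|}\Big)^{2+\epsilon}<\infty.\tag{1.2}$$
Denisov [D] showed that $\gamma\in\ell^2$ does not suffice.
* Damanik and Simon [DS] proved (1.1) in an $L^2$ sense when $v\in\ell^2$ and $\sum b_n$, $\sum c_n$ converge.
* Denisov and Young [DY] proved existence and completeness of $W_\pm[0]$ for Szegő class measures on the interval whose associated Verblunsky coefficients satisfy
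$$\log n\sum_{k=n}^{2n}|\gamma_k|^2\to0 .\tag{1.3}$$

### New results

Write $\operatorname{Log}x=\log(e+x)$. The first theorem replaces both weights in (1.2) by their square roots.

**Theorem 1.** *Let $\kappa>1$ and suppose that $\sum v_n^2\omega_n<\infty$, where*
$$\omega_n=\min\Big\{\operatorname{Log}n,\ \operatorname{Log}\tfrac1{v_n}\,\big(\operatorname{Log}\operatorname{Log}\tfrac1{v_n}\big)^{\kappa}\Big\}.$$
*Then (1.1) holds for a.e. $\theta$, with a real measurable $\eta_0$. Likewise, if a measure on the unit circle satisfies this condition with $v_n=|\gamma_n|$, then its reversed orthonormal polynomials $\varphi_n^*$ converge a.e. to the reciprocal of the Szegő function.*

The hypothesis covers every $\ell^p$ with $p<2$. An exceptional set is unavoidable, since $b_n=O(1/n)$ already allows embedded eigenvalues.

To reach all of $\ell^2$, define
$$q_k=\frac{b_k+c_kz}{z-z^{-1}},\qquad f_k=q_kz^{2k},\qquad \Gamma_n=-\operatorname{Im}\sum_{0\le j<k<n}f_k\overline{f_j},\qquad \Phi_n=\Lambda_n+\Gamma_n .$$
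Call a bounded $\mathbb Z_+$-valued function $\nu$ *unimodal* if each set $\{\nu>k\}$ is an interval, possibly empty. Constants and the functions $\nu_t$ are examples.

**Theorem 2.** *Let $v\in\ell^2$. There is a real measurable function $\eta$ with the following properties.*

*(a) If $\nu$ runs through unimodal functions tending to infinity locally uniformly on $(0,\pi)$, then*
$$P_\nu(2\cos\theta)-A\sin\big((\nu+1)\theta+\Phi_\nu+\eta\big)\to0\quad\text{in measure.}$$

*(b) $W_\pm[\Phi]$ exist, are complete, and equal $\mathcal F^*e^{\pm i\eta}\mathcal F_0$. The scattering matrix is therefore $e^{-2i\eta}$.*

*(c) $W_\pm[0]$ exist iff $e^{i\Phi_{\nu_t}}$ converges in measure, and $W_\pm[\Lambda]$ exist iff $e^{i\Gamma_{\nu_t}}$ does. They are complete whenever they exist.*

*(d) $W_\pm[\Lambda]$ exist if*
$$\sum_{k=n}^{2n}v_k^2\operatorname{Log}(1/v_k)\to0 .\tag{1.4}$$
*If moreover $\sum b_n$ and $\sum c_n$ converge, then $W_\pm[0]$ exist.*

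Condition (1.4) holds for $v\in\ell^p$, $p<2$. It also holds if $\log n\sum_{k=n}^{2n}v_k^2\to0$, as one sees by separating the terms with $v_k\le1/n$. By the Geronimus relations (7.1), part (d) therefore contains the theorem of [DY].

**Theorem 3.** *Let $0\le\omega'_n=o(\log n)$ and $0<\delta\le1$. There are two Jacobi matrices, one with $a_n\equiv1$ and one with a Szegő class measure on $[-2,2]$, each with these properties:*

1. *$\sum b_n$ and $\sum c_n$ converge, and $v_n\le C\delta(n\log n)^{-1/2}$ for $n\ge2$, with $C$ absolute.*
2. *$\sum v_n^2\omega_n'<\infty$, and $\sum v_n^2(\operatorname{Log}(1/v_n))^{s}<\infty$ for all $0\le s<1$.*
3. *$W_\pm[0]$ and $W_\pm[\Lambda]$ do not exist, and (1.1) fails a.e. on an interval, for any choice of $\eta_0$.*

So the weight $\log n$ in Theorem 1 is optimal, and $o(1)$ in (1.3) or (1.4) cannot be replaced by a small constant. Theorem 2 does not extend to $\ell^p$ with $p>2$, where the absolutely continuous spectrum may be empty [KLS]. I do not claim a.e. convergence in Theorem 2(a), nor that the iterated logarithm in Theorem 1 is necessary.

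**Sources of ideas.** The recursion of §2 is a form of the Geronimo–Case equations [GC]. Section 4 combines the stopping index of Kolmogorov–Seliverstov–Plessner with a Christoffel–Darboux type identity. Polynomials of $\theta$-dependent degree also govern the wave operators in [DY]. The chirp in §7 follows Muscalu, Tao and Thiele [MTT], and a logarithmic accumulation of phase also underlies [D].

## 2. Preliminaries

From now on $v\in\ell^2$, and $I\subset(0,\pi)$ is a compact interval. Constants $C,c>0$ may depend on $I$ and $J$. It suffices to check convergence in measure, or a.e., on each $I$.

We use the Hardy–Littlewood and Bernstein inequalities and the following classical results.

* **Carleson–Hunt:** $\big\|\sup_{m<n}|\sum_{m\le k<n}x_ke^{ik\theta}|\big\|_{L^2}\le C\|x\|_{\ell^2}$.
* **Kolmogorov:** if $u\in H^1$ and $u(0)=0$, then $|\{|u|>\delta\}|\le C\delta^{-1}\|\operatorname{Re}u\|_1$.
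* **M. Riesz:** the Riesz projection has norm at most $C/(p-1)$ on $L^p$, $1<p\le2$.
* **F. and M. Riesz:** a measure on the circle annihilating all analytic polynomials equals $u\,d\theta$ with $u\in H^1$, $u(0)=0$.

### The recursion

Set $a_{-1}=1$. Let $u$ solve $a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}=(z+z^{-1})u_n$ for $n\ge0$, with fixed real data $(u_{-1},u_0)\ne0$. Unless stated otherwise, $u=P$, with data $(0,1)$. Put
$$D_n=D_n[u]=z^n(u_n-za_{n-1}u_{n-1}).$$
The recurrence gives $a_nD_{n+1}=D_n-z^{n+1}(b_n+c_nz)u_n$. Hence, for $\theta\in(0,\pi)$, we have $D_n\ne0$ and
$$u_n\sin\theta=\operatorname{Im}(z^{n+1}\overline{D_n}),\qquad a_nD_{n+1}=D_n+q_n(D_n-z^{2n+2}\overline{D_n}).\tag{2.1}$$
Note that $\operatorname{Re}q_k=c_k/2$, $\operatorname{Im}q_k=\Lambda_k-\Lambda_{k+1}$ and $|1+q_k|^2-|q_k|^2=a_k^2$. Thus $U_k=e^{i\Lambda_k}(D_k,\ z^{2k+2}\overline{D_k})^{T}$ satisfies
$$U_{k+1}=B_kU_k,\qquad B_k=\frac{e^{-i\operatorname{Im}q_k}}{a_k}\begin{pmatrix}1+q_k&-q_k\\-z^2\overline{q_k}&z^2(1+\overline{q_k})\end{pmatrix}.\tag{2.2}$$
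With $\sigma=\operatorname{diag}(-1,1)$,
$$B_k^*\sigma B_k=\sigma,\qquad B_k=\begin{pmatrix}1+O(v_k^2)&-q_k+O(v_k^2)\\O(v_k)&z^2+O(v_k)\end{pmatrix},\qquad |U_k^{(1)}|=|U_k^{(2)}|>0.\tag{2.3}$$
The error bounds hold near $I$, also for each $\theta$-derivative. Since $\|B_k^{-1}\|=\|B_k\|\le C$, (2.1) gives
$$|D_{k+1}-D_k|\le Cv_k\min(|D_k|,|D_{k+1}|).\tag{2.4}$$

### Maximal functions

Let $v_k^*$ be the supremum of the averages of $v$ over intervals containing $k$. Then $v\le v^*\in\ell^2$. Put
$$\varepsilon_N^2=\sum_{k\ge N}(v_k^*)^2,\qquad \mathcal C_N(\theta)=\sup_{N\le m<n}\Big(\Big|\sum_{m\le k<n}b_kz^{2k}\Big|+\Big|\sum_{m\le k<n}c_kz^{2k}\Big|\Big).$$
By Carleson–Hunt, $\|\mathcal C_N\|_2\le C\varepsilon_N$. So $\mathcal C_0<\infty$ and $\mathcal C_N\downarrow0$ a.e. The sets $\{\mathcal C_N\le1\}$ are closed.

Let $Q_{N,n}=\sum_{N\le j<k<n}f_k\overline{f_j}$. Then $2\operatorname{Re}Q_{N,n}=|\sum f_k|^2-\sum|f_k|^2$, with sums over $N\le k<n$. Consequently, on $I$,
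$$|\operatorname{Re}Q_{N,n}|\le C(\mathcal C_N^2+\varepsilon_N^2),\qquad \Gamma_n-\Gamma_N=-\operatorname{Im}Q_{N,n}+O(\mathcal C_0\mathcal C_N).\tag{2.5}$$
Below, $N$ is always large enough that $\varepsilon_N$ is small.

## 3. Asymptotics along unimodal indices

**Lemma 4.** *Let $G\subset I$ be closed and let $\nu:I\to\{N,\dots,M\}$ be unimodal. Let $\rho_k$, $N\le k<M$, be continuous on $I+i[0,1]$ and holomorphic inside. Put $L_n=\sum_{N\le k<n}\rho_k$ and*
$$\Sigma=\sum_k\Big(\sup_{x\in G}\int_0^1|\rho_k(x+iy)|\,dy+\sup_{x\in I}|\rho_k(x+i)|\Big).$$
*Suppose $\operatorname{Re}L_n\ge-\beta$ on $I$ for $N\le n\le M$, where $0\le\beta\in L^1(I)$. Then*
$$|\{\theta\in G:|L_\nu|>\delta\}|\le C\delta^{-1}(\Sigma+\|\beta\|_1).$$

*Proof.* Let $I_k$ be the convex hull of $G\cap\{\nu>k\}$. These intervals decrease, have their endpoints in $G$, and satisfy $I_k\cap G=\{\nu>k\}\cap G$. Put $F=\sum\rho_k1_{I_k}$, extended by zero to the circle. At each point of $I$, $F$ equals some $L_n$, so $\operatorname{Re}F\ge-\beta$. On $G$ we have $F=L_\nu$.

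Cauchy's theorem on the rectangles $I_k+i[0,1]$ gives, for every polynomial $p$,
$$\Big|\int F(\theta)p(e^{i\theta})\,d\theta\Big|\le\pi\Sigma\max_{|\zeta|\le1}|p(\zeta)|.$$
Taking $p=1$ gives $\|\operatorname{Re}F\|_1\le\pi\Sigma+2\|\beta\|_1$. By Hahn–Banach and F. and M. Riesz, there is $u\in H^1$ with $u(0)=0$ and $\|F-u\|_1\le\pi\Sigma$. Apply Kolmogorov's inequality to $u$ and Chebyshev's inequality to $F-u$. ∎

Now let $\theta=x+iy$ range over $\mathcal R=I'+i[0,2]$, where $I'\subset(0,\pi)$ is a compact interval containing $I$ in its interior. The function $\tilde q_k(\theta)=q_k(-\theta)$ continues $\overline{q_k}$ holomorphically, and $|q_k|+|\tilde q_k|\le Cv_k$ on $\mathcal R$. Put
$$\ell_k=-\sum_{N\le j<k}z^{2(k-j)}\tilde q_j .$$
For real $\theta$ we have $Q_{N,n}=-\sum_{N\le k<n}q_k\ell_k$. Abel summation gives
$$|\ell_k|\le C\sum_{N\le j<k}e^{-y(k-j)}v_j\le\frac{Cv_k^*}y,\qquad |\ell_k(x+iy)|\le C\,\mathcal C_N(x).\tag{3.1}$$

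**Lemma 5.** *The recursion*
$$r_N=0,\qquad r_{k+1}=z^2\,\frac{r_k-\tilde q_k(1-r_k)}{1+q_k(1-r_k)}\tag{3.2}$$
*defines functions continuous on $\mathcal R$ and holomorphic inside. They satisfy $|r_k|\le C$ and $|r_k-\ell_k|\le C(v_k^*/y)^2$.*

*Proof.* Let $s_N=z$ and $s_{k+1}=a_k^2/d_k$, where $d_k=z+z^{-1}-b_k-s_k$. Since $\operatorname{Im}(z+z^{-1})\le0$, induction gives $\operatorname{Im}s_k>0$. Put $r_k=(z-s_k)/(z^{-1}-s_k)$. Then $1-r_k=(z^{-1}-z)/(z^{-1}-s_k)$ is bounded, because $|z^{-1}-s_k|\ge\sin x$. Dividing the identities
$$(z-s_{k+1})d_k=z(z-s_k-b_k-c_kz^{-1}),\qquad (z^{-1}-s_{k+1})d_k=z^{-1}(z^{-1}-s_k-b_k-c_kz)$$
gives (3.2).

It follows that $r_{k+1}=z^2\big(r_k-\tilde q_k+O(v_k|r_k|+v_k^2)\big)$. First, this yields $|r_k|\le C\sum_{N\le j<k}e^{-2y(k-j)}v_j$. Substituting this bound back,
$$|r_k-\ell_k|\le C\sum_{N\le i\le j<k}e^{-2y(k-i)}v_iv_j\le C\Big(\sum_{N\le j<k}e^{-y(k-j)}v_j\Big)^2\le C(v_k^*/y)^2.\qquad∎$$

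**Proposition 6.** *There is a real measurable $\eta$ such that, for $\nu$ as in Theorem 2(a),*
$$D_\nu e^{i\Phi_\nu}\to A\sin\theta\;e^{-i\eta}\quad\text{in measure.}$$

Together with (2.1), this proves Theorem 2(a).

*Proof. Convergence.* Let $u$ be any solution as in §2, and put $Z_n=D_n[u]e^{i\Phi_n}=U_n^{(1)}e^{i\Gamma_n}$. By (2.2) and (3.2), for real $\theta$ the first column of $B_{n-1}\cdots B_N$ is $X_n(1,r_n)^T$, where
$$X_n=\prod_{N\le k<n}\frac{e^{-i\operatorname{Im}q_k}}{a_k}\big(1+q_k(1-r_k)\big)=\exp\big(Q_{N,n}+L_n+O(\varepsilon_N^2)\big).$$
Here $L_n=\sum_{N\le k<n}\rho_k$ with $\rho_k=-q_k(r_k-\ell_k)$. The matrix product preserves $\sigma$, so
$$|X_n|\ge1,\qquad \big|U_n^{(1)}/U_N^{(1)}-X_n\big|=(|X_n|^2-1)^{1/2}.\tag{3.3}$$
In particular $\operatorname{Re}L_n\ge-C(\mathcal C_N^2+\varepsilon_N^2)$, by (2.5).

Take $G=I\cap\{\mathcal C_N\le1\}$. For $x\in G$, Lemma 5 and (3.1) give
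$$|\rho_k(x+iy)|\le Cv_k\min\{1,(v_k^*/y)^2\}.$$
Also $|\rho_k(x+i)|\le Cv_k(v_k^*)^2$ on $I$. Hence $\Sigma\le C\sum_{k\ge N} v_kv_k^*\le C\varepsilon_N^2$. By Lemma 4, every unimodal $\nu\ge N$ satisfies
$$|\{\theta\in I:|L_\nu|>\delta\}|\le C(1+\delta^{-1})\varepsilon_N^2 .$$
By (2.5), $X_ne^{i(\Gamma_n-\Gamma_N)}=\exp\big(L_n+O(\mathcal C_0\mathcal C_N+\varepsilon_N^2)\big)$. With (3.3), this shows that for every $\delta>0$,
$$\sup_{\nu\ge N\text{ unimodal}}|\{\theta\in I:|Z_\nu/Z_N-1|>\delta\}|\to0\qquad(N\to\infty).\tag{3.4}$$
Choose $N_j\uparrow\infty$ with $|\{\theta\in I:|Z_{N_{j+1}}/Z_{N_j}-1|>2^{-j}\}|\le2^{-j}$. By Borel–Cantelli, $Z_{N_j}$ converges a.e. on $I$ to a finite nonzero limit $Z[u]$. By (3.4), $Z_\nu\to Z[u]$ in measure.

*The modulus.* Let $J^{(n)}$ have the coefficients of $J$ for $k<n$ and those of $J_0$ for $k\ge n$. Let $m(\lambda)=\langle(J-\lambda)^{-1}e_0,e_0\rangle$, and define $m^{(n)}$ similarly. Let $\tilde P$ be the solution with data $(-1,0)$.

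For $|z|<1$ and $\operatorname{Im}z>0$, the square summable solution for $J^{(n)}$ has data $(-1,m^{(n)})$. It is proportional to $z^k$ for $k\ge n$, so its $D_n$ vanishes. Thus
$$m^{(n)}(z+z^{-1})=-D_n[\tilde P]/D_n[P].$$
Therefore $m^{(n)}(2\cos\theta-i0)$ converges in measure. The Wronskian identity $a_{n-1}(\tilde P_nP_{n-1}-\tilde P_{n-1}P_n)=1$ shows that its imaginary part is $-\sin\theta/|D_n[P]|^2$.

In the lower half-plane the functions $(m^{(n)}-i)^{-1}$ are bounded by $1$ and converge pointwise to $(m-i)^{-1}$. Their boundary values therefore converge weak-\*, and the limit in measure of $m^{(n)}$ must be $m(2\cos\theta-i0)$. Hence $\pi w=\sin\theta/|Z[P]|^2$, that is, $|Z[P]|=A\sin\theta$. ∎

## 4. Almost everywhere asymptotics

In this section, integrals and measures are taken with respect to $d\theta/\pi$ on $\mathbb R/\pi\mathbb Z$. Put $\mathsf h(x)=x\log(e/x)$.

**Lemma 7.** *Let $N\le m\le n$, and let $I\supset G_m\supset\dots\supset G_n\supset G_{n+1}=\varnothing$ be measurable. Let $U_k$ be measurable, with $U_{k+1}=B_kU_k$ and $|U_k|\le3$ on $G_k$. Then*
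$$\mathcal T:=\sup_{\|g\|_\infty\le1}\sum_{k=m}^n\Big|\int_{G_k}U_k^{(2)}g\Big|^2\le C\Big(1+\sum_{k=m}^n\mathsf h(|G_k\setminus G_{k+1}|)\Big).$$

*Proof.* Let $\Pi$ be the orthogonal projection onto the closed span of $z^{2j}$, $j\ge1$. For $\mathbb C^2$-valued $F$ put $\mathcal E(F)=\langle\sigma\Pi F,F\rangle$. Fix $g$ and let $F_k=U_kg1_{G_k}$.

For a smooth function $B$, the commutator $\Pi B-B\Pi$ has kernel $(B(\theta')-B(\theta))/(e^{2i(\theta'-\theta)}-1)$. Since $B_k^*\sigma B_k=\sigma$ on $I$, the difference $\mathcal E(B_kF_k)-\mathcal E(F_k)$ is the quadratic form, evaluated at $F_k$, of the kernel
$$\frac{B_k(\theta)^*\sigma\,(B_k(\theta')-B_k(\theta))}{e^{2i(\theta'-\theta)}-1}=\begin{pmatrix}O(v_k^2)&O(v_k)\\O(v_k)&1+O(v_k)\end{pmatrix}.$$
By (2.3), these bounds hold with all derivatives near $I\times I$.

Multiply the error terms by a smooth cutoff equal to $1$ on $I\times I$, and expand them in double Fourier series. With $y_k=\sum_j(1+j^2)^{-1}|\int F_k^{(2)}z^{2j}|$ we get
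$$\mathcal E(B_kF_k)-\mathcal E(F_k)=\Big|\int F_k^{(2)}\Big|^2+O(v_ky_k^2+v_ky_k+v_k^2).\tag{4.1}$$
Each $gz^{2j}$ is admissible in the definition of $\mathcal T$, so $\sum y_k^2\le C\mathcal T$.

Next, $B_kF_k=F_{k+1}+R_k$, where $R_k$ is bounded and supported on a set of measure $x_k=|G_k\setminus G_{k+1}|$. Since $F_{k+1}$ is also bounded,
$$|\mathcal E(B_kF_k)-\mathcal E(F_{k+1})|\le C\|\Pi R_k\|_1\le\frac{Cx_k^{1/p}}{p-1}\le C\,\mathsf h(x_k).\tag{4.2}$$
Here, for $x_k>0$, we chose $1-1/p=1/(2\log(e/x_k))$.

Sum (4.1) over $k$ and use (4.2). The terms $\mathcal E(F_k)$ telescope, and $|\mathcal E(F_m)|\le C$. Taking the supremum over $g$ gives
$$\mathcal T\le C+C\sum\mathsf h(x_k)+C\varepsilon_N(\mathcal T+\mathcal T^{1/2}).$$
Since $\mathcal T$ is finite and $\varepsilon_N$ is small, the lemma follows. ∎

**Proof of Theorem 1.** Fix $0<\delta<1$ and $M>N$. Put $\hat U_k=U_k/U_N^{(1)}$ and
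$$E=\Big\{\theta\in I:\max_{N<n\le M}|\hat U_n^{(1)}-1|>\delta\Big\}.$$
On $E$, let $\tau$ be the first $n>N$ with $|\hat U_n^{(1)}-1|>\delta$. Put $E_k=\{\theta\in E:\tau>k\}$ for $N\le k<M$. Then $|\hat U_k|\le3$ on $E_k$.

Choose a unimodular $g$ with $(\hat U^{(1)}_\tau-1)g=|\hat U^{(1)}_\tau-1|$ on $E$. By (2.3),
$$\delta|E|\le\sum_{k=N}^{M-1}\int_{E_k}(\hat U_{k+1}^{(1)}-\hat U_k^{(1)})g\le\sum_{k=N}^{M-1}v_kt_k+C\sum_{k\ge N}v_k^2,\tag{4.3}$$
where
$$t_k=\sum_{j=0,1}\Big|\int_{E_k}\hat U_k^{(2)}\,\frac{gz^j}{z-z^{-1}}\Big|.$$

Let $S$ be any nonempty set of integers in $[N,M)$. Apply Lemma 7 on $[\min S,\max S]$ with $G_k=E_{k'}$, where $k'$ is the least element of $S$ with $k'\ge k$. The set $G_k\setminus G_{k+1}$ is empty unless $k\in S$. By concavity of $\mathsf h$,
$$\sum_{k\in S}t_k^2\le C\big(1+|E_{\min S}\setminus E_{\max S}|\log\#S\big).\tag{4.4}$$

First take $S=[2^{2^l},2^{2^{l+1}})\cap[N,M)$. The sets $E_{\min S}\setminus E_{\max S}$ are disjoint for different $l$. Dividing (4.4) by $2^l$ and summing gives $\sum t_k^2/\operatorname{Log}k\le C$. So the indices with $\omega_k=\operatorname{Log}k$ contribute at most $C(\sum_{k\ge N}v_k^2\omega_k)^{1/2}$ to $\sum v_kt_k$.

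Split the remaining indices into the sets $S_l$, $l\ge0$, on which $2^{-2^{l+1}}<v_k\le2^{-2^l}$. Then $\#S_l\le2^{2^{l+2}}$, and $\omega_k\ge c\,2^l(l+1)^\kappa$ on $S_l$. By (4.4) and Cauchy–Schwarz, these indices contribute at most
$$C\sum_l2^{l/2}\|v\|_{\ell^2(S_l)}\le C_\kappa\Big(\sum_{k\ge N}v_k^2\omega_k\Big)^{1/2}.$$

Letting $M\to\infty$ in (4.3), we obtain
$$\Big|\Big\{\theta\in I:\sup_{n>N}\big|U_n^{(1)}/U_N^{(1)}-1\big|>\delta\Big\}\Big|\le\frac{C_\kappa}\delta\Big(\sum_{k\ge N}v_k^2\omega_k\Big)^{1/2}.$$
The right side tends to $0$ as $N\to\infty$. Hence $U_n^{(1)}=D_ne^{i\Lambda_n}$ converges a.e. By Proposition 6, the limit has modulus $A\sin\theta$. Now (2.1) gives (1.1).

On the unit circle, take $U_k=(\varphi_k^*(z^2),\,z^2\varphi_k(z^2))^T$. The Szegő recursion reads $U_{k+1}=B_kU_k$ with
$$B_k=(1-|\gamma_k|^2)^{-1/2}\begin{pmatrix}1&-\gamma_k\\-\overline{\gamma_k}z^2&z^2\end{pmatrix}.$$
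Then (2.3) holds with $\gamma_k$ in place of $q_k$. The same proof, with $t_k=|\int_{E_k}\hat U_k^{(2)}g|$, shows that $\varphi_n^*$ converges a.e. The limit is the reciprocal of the Szegő function, since for $\gamma\in\ell^2$ that is the limit in measure [S, Theorem 2.4.1]. ∎

## 5. The quadratic phase

Put $V_t=\sqrt t\,v^*_{\nu_t}$. On a compact interval $K\subset(0,\pi)\setminus\{\pi/2\}$, for large $t$, we have $\nu_t\ge ct$, and each level set of $\nu_t$ has measure $O(1/t)$. Thus $\int_KV_t^2\le C\sum_{k\ge ct}(v_k^*)^2$, and
$$V_t\to0\quad\text{in measure.}\tag{5.1}$$

**Lemma 8.** *The following limits hold in measure.*

*(a) $\Gamma_n$ converges to a function $\Gamma_\infty$.*

*(b) Under (1.4), $\Gamma_{\nu_t}\to\Gamma_\infty$.*

*(c) If $|h|=|h(t)|\le t^{-1/2}$ and $\Psi$ is $\Lambda$ or $\Gamma$, then $\Psi_{\nu_t(\theta+h)}(\theta+h)-\Psi_{\nu_t(\theta)}(\theta)\to0$.*

*Proof.* (a) The function
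$$4\sin^2\theta\;Q_{N,n}=\sum_{N\le j<k<n}(b_k+c_kz)(b_j+c_jz^{-1})z^{2(k-j)}$$
is a polynomial in $z$ vanishing at $0$. By Parseval, its real part has $L^1$ norm $O(\varepsilon_N^2)$ on the circle. Kolmogorov's inequality and (2.5) show that $\Gamma_n$ is Cauchy in measure.

(b) Let $N=\min_I\nu_t\ge ct$ and $M=\lfloor2t\rfloor$. By (a) and (2.5), it suffices to show that $Q_{N,\nu_t}\to0$ in measure. Apply Lemma 4 with $\rho_k=-q_k\ell_k$, $G=I\cap\{\mathcal C_N\le1\}$ and $\beta=C(\mathcal C_N^2+\varepsilon_N^2)$. Splitting the $y$-integral at $v_k$ and using (3.1),
$$\Sigma\le C\varepsilon_N^2+C\sum_{N\le j<k<M}\frac{v_jv_ke^{-v_k(k-j)}}{k-j}.$$
With $m=k-j$ and $u=\max(v_j,v_k)$, the numerator is at most $u\min(u,1/m)$. Also
$$\sum_{m\ge1}\frac{u\min(u,1/m)}m\le Cu^2\operatorname{Log}(1/u).$$
Therefore $\Sigma\le C\varepsilon_N^2+C\sum_{N\le k<M}v_k^2\operatorname{Log}(1/v_k)$, which tends to $0$ by (1.4).

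(c) We have $|\Psi_{k+1}-\Psi_k|\le Cv_k(1+\mathcal C_0)$ and $|\nu_t(\theta+h)-\nu_t(\theta)|\le2\sqrt t+1$. So replacing the index $\nu_t(\theta+h)$ by $n=\nu_t(\theta)$ costs at most $C(1+\mathcal C_0)V_t$, evaluated at $\theta+h$. This tends to $0$ in measure by (5.1).

It remains to estimate $\Psi_n(\theta+h)-\Psi_n(\theta)$. For $\Lambda$ this is $O(t^{-1/2}\sum_{k<2t}v_k)=o(1)$.

For $\Gamma$, fix $N$ and apply Lemma 4 with $\nu=\nu_t$ and
$$\rho_k(\theta)=(q_k\ell_k)(\theta)-(q_k\ell_k)(\theta+h),\qquad G=\{x\in I:\mathcal C_N(x)\le1,\ \mathcal C_N(x+h)\le1\}.$$
By (2.5) we may take $\|\beta\|_1\le C\varepsilon_N^2$. By (3.1) and Cauchy's estimate, $|\rho_k|\le Cv_k|h|v_k^*/y^2$ on $I+i(0,1]$. For $x\in G$ we also have $|\rho_k|\le Cv_k$. Hölder's inequality gives
$$\Sigma\le C|h|^{1/2}\sum_{N\le k<2t}(v_k^*)^{3/2}\le C\varepsilon_N^{3/2}.$$
Thus, for all large $t$, the set where $|Q_{N,n}(\theta+h)-Q_{N,n}(\theta)|>\delta$ has measure at most $C(1+\delta^{-1})\varepsilon_N^{3/2}$. Now use (2.5) and the continuity of $\Gamma_N$, letting first $t\to\infty$ and then $N\to\infty$. ∎

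## 6. Wave operators

Extend functions on $(0,\pi)$ to be odd and $2\pi$-periodic. Call a family $(g_t)$ *slow* if $|g_t|\le1$ and
$$\sup_{|h|\le t^{-1/2}}\|g_t(\cdot+h)-g_t\|_2\to0 .$$

**Proposition 9.** *For every slow family, as $t\to+\infty$,*
$$\big\|e^{itJ}e^{-itJ_0}\mathcal F_0^*g_t-\mathcal F^*e^{i(\Phi_{\nu_t}+\eta)}g_t\big\|\to0.$$

*Proof.* Replacing $g_t$ by its Fejér mean of order $\lfloor\sqrt t\rfloor$ changes it by $o(1)$ in $L^2$. So we may assume that $g_t$ is an odd trigonometric polynomial of degree at most $\sqrt t$, with $|g_t|\le1$. By Bernstein's inequalities, $|g_t^{(j)}|\le t^{j/2}$ on $\mathbb R$, and $|g_t|\le e$ in the strip $|\operatorname{Im}\theta|\le t^{-1/2}$. Put
$$T_t=\mathcal Fe^{itJ}e^{-itJ_0}\mathcal F_0^*,\qquad \tilde T_t=(4\pi t)^{-1/2}\int_{\mathbb R}e^{-s^2/(4t)}\,T_{t+s}\,ds .$$

*Step 1: $\|(T_t-\tilde T_t)g_t\|\to0$.* Take $\chi\in C_c^\infty((0,\pi)\setminus\{\pi/2\})$. For $|\tau-t|\le t/2$, let $u(\tau)=e^{-i\tau J_0}\mathcal F_0^*(\chi g_t)$. The coordinate $u_n(\tau)$ is a combination of the two integrals $\int_0^\pi e^{i\phi}\chi g_t\,d\theta$ with $\phi=\pm(n+1)\theta-2\tau\cos\theta$.

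In the variable $x=\sqrt t\,\theta$, the amplitude has two bounded derivatives. The function $p=d\phi/dx$ satisfies $c\le|p'|\le C$ and $|p''|\le C$ on two intervals covering the support. Integrate by parts twice using $(1+p^2)^{-1}(1-ip\,\partial_x)e^{i\phi}=e^{i\phi}$. This gives, uniformly in $n$,
$$|u_n(\tau)|\le Ct^{-1/2}\int(1+p^2)^{-1}dx\le Ct^{-1/2}.$$
For fixed $n$, two integrations by parts against $e^{-2i\tau\cos\theta}$ give $u_n(\tau)=O(1/t)$. Since $v\in\ell^2$, dominated convergence gives $\sup_\tau\|(J-J_0)u(\tau)\|=o(t^{-1/2})$.

Hence, for $|s|\le t/2$,
$$\|(T_{t+s}-T_t)g_t\|\le|s|\,o(t^{-1/2})+2\|1-\chi\|_{L^2(0,\pi)}.$$
Average over $s$, and then let $\|1-\chi\|_{L^2(0,\pi)}\to0$.

*Step 2: localization.* Fix $\theta\in I$. Put $\mu=2t\sin\theta$, $\xi(x)=2\cos\theta-2\cos x$ and $h(x)=g_t(x)e^{it\xi-t\xi^2}$. The function $h$ is odd, periodic and entire. Evaluating the Gaussian integral and using (2.1),
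$$A\sin\theta\,(\tilde T_tg_t)(\theta)=\sum_{m\ge1}\hat h(m)\big(z^m\overline{D_{m-1}}-z^{-m}D_{m-1}\big).\tag{6.1}$$
The series converges in measure, so (6.1) holds at a.e. point where the series converges absolutely.

Let $\Theta(\zeta)=\pi^{-1/2}\int_{-\infty}^\zeta e^{-s^2}ds$. This entire function satisfies $\Theta(\zeta)+\Theta(-\zeta)=1$ and $|\Theta(a+ib)|\le e^{b^2-a_-^2}$, where $a_-=\max(-a,0)$. Put $H(x)=h(x)\Theta(\sqrt t\sin x)$. Then $h(x)=H(x)-H(-x)$.

For real $x$ with $|x-\theta|\le\pi$ we have $\xi(x)^2+(\sin x)_-^2\ge c(x-\theta)^2$. For $|y|\le t^{-1/2}$ we have $\xi(x+iy)=\xi(x)+2iy\sin x+O(1/t)$. Therefore
$$|H(x+iy)|\le C\exp\big(-\mu y+2\sqrt t\,|x-\theta|-ct(x-\theta)^2\big).$$
Shifting the contour to $y=\pm t^{-1/2}$ gives
$$|\hat H(m)|\le Ct^{-1/2}e^{-|m-\mu|/\sqrt t}\qquad(m\in\mathbb Z).\tag{6.2}$$
For $m\ge1$, the same bound holds for $\hat h(m)=\hat H(m)-\hat H(-m)$.

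*Step 3: freezing the index.* By (2.4),
$$|D_{m-1}-D_{\nu_t}|\le|D_{\nu_t}|\Big(\exp\frac{CV_t\,(|m-\mu|+2)}{\sqrt t}-1\Big).$$
Where $CV_t\le1/2$, the series (6.1) therefore converges absolutely, and replacing $D_{m-1}$ by $D_{\nu_t}$ costs $O(V_t|D_{\nu_t}|)$. By (6.2), $\sum_{m\le0}|\hat H(m)|=O(e^{-c\sqrt t})$. So (6.1) equals
$$\overline{D_{\nu_t}}\,H(\theta)-D_{\nu_t}H(-\theta)+O\big(|D_{\nu_t}|(V_t+e^{-c\sqrt t})\big).$$
Here $H(\theta)=g_t(\theta)+o(1)$ and $H(-\theta)=o(1)$.

Put $\tilde g_t=e^{i(\Phi_{\nu_t}+\eta)}g_t$. By (5.1), Proposition 6 and Step 1, $T_tg_t-\tilde g_t\to0$ in measure. This difference is bounded in $L^2$, so it tends to $0$ in $L^1$. Since $|\tilde g_t|\le1$,
$$\big\|e^{itJ}e^{-itJ_0}\mathcal F_0^*g_t-\mathcal F^*\tilde g_t\big\|^2=2\|\tilde g_t\|^2-2\operatorname{Re}\langle T_tg_t,\tilde g_t\rangle\to0.\qquad∎$$

**Proof of Theorem 2(b)–(d).** Let $\Psi\in\{0,\Lambda,\Phi\}$ and $|g|\le1$. By Lemma 8(c), the family $e^{-i\Psi_{\nu_t}}g$ is slow. By Proposition 9 and density,
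$$e^{itJ}e^{-itJ_0}\mathcal F_0^*e^{-i\Psi_{\nu_t}}-\mathcal F^*e^{i(\Phi_{\nu_t}-\Psi_{\nu_t}+\eta)}\to0\quad\text{strongly.}$$
Unimodular multipliers converge strongly iff they converge in measure, and the limit is then unimodular. Since $\mathcal F^*$ is an isometry onto the absolutely continuous subspace, (b) and (c) follow for $W_+$. Complex conjugation gives them for $W_-$. Part (d) follows from (c) and Lemma 8(b). ∎

## 7. Proof of Theorem 3

**Construction.** Fix a nonzero $\chi\in C_c^\infty((\frac12,1))$ with $0\le\chi\le1$, and a real function $\phi$ with $\phi'(s)=2\arcsin(s/2)$. Choose large even integers $T_j\ge2^{2^j}$ with $T_{j+1}\ge8T_j$ and
$$\sum_j\frac{\max_{n\le T_j}\omega_n'}{\log T_j}<\infty .$$
For $T=T_j$ and $T/2\le k\le T$, put
$$\beta_k=2\delta\,(T\log T)^{-1/2}\chi(k/T)\cos\big(T\phi(k/T)\big).$$
Put $\beta_k=0$ for all other $k$. The first matrix has $a_n=1$ and $b_n=\beta_n-\beta_{n-1}$.

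For the second we use the Geronimus relations (see [DY, §1]). A real $\ell^2$ sequence $\gamma_n\in(-1,1)$, with $\gamma_{-1}=-1$, defines a Szegő class measure on $[-2,2]$ whose Jacobi coefficients are
$$a_n^2=(1-\gamma_{2n-1})(1-\gamma_{2n}^2)(1+\gamma_{2n+1}),\qquad b_n=(1-\gamma_{2n-1})\gamma_{2n}-(1+\gamma_{2n-1})\gamma_{2n-2}.\tag{7.1}$$
Take $\gamma_{2n}=\beta_n$ and $\gamma_{2n+1}=0$ for $n\ge0$. This gives the same $b_n$, with $c_0=1$ and $c_n=-\beta_n^2$ for $n\ge1$.

For both matrices $\sum b_n$ telescopes, $c\in\ell^1$, and $v_k\le C\delta(T\log T)^{-1/2}$ on each block. Properties 1 and 2 follow, and $\Lambda_n$ converges pointwise.

**Reduction to a model.** Both pairs $(b,c)$ differ by $\ell^1$ sequences from the following model. It has $c=0$, $b=0$ off the blocks, and, on each block,
$$b_k=\frac{\delta\,(u_k+\overline{u_k})}{\sqrt{T\log T}},\qquad u_k=\alpha(k/T)e^{iT\phi(k/T)},\qquad \alpha=\chi\,(1-e^{-i\phi'}).$$
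An $\ell^1$ change of the coefficients changes $\Gamma_n$ by an a.e. convergent sequence. Indeed, if $f'=f+d$ with $\sum|d_k|<\infty$, the double sum changes by
$$\sum_{k<n}d_k\sum_{j<k}\overline{f'_j}+\sum_{j<n}\overline{d_j}\sum_{j<k<n}f_k .$$
This converges a.e. by Carleson's theorem and dominated convergence. It therefore suffices to prove (7.3) below for the model.

**The resonant sum.** Fix $\theta\in K=(\arcsin\frac14,\frac\pi6)$. Constants may now depend on $\theta$. Put $s=2\sin\theta\in(\frac12,1)$ and $m_k=Ts-k$. Then $\phi'(s)=2\theta$ and $\phi''(s)=1/\cos\theta$. All sums below start at $T/2$. We have
$$4\sin^2\theta\;Q_{T/2,\nu_T}=\frac{\delta^2}{T\log T}\sum_{k<\nu_T}(u_k+\overline{u_k})(y_k+y_k'),$$
where $y_k=\sum_{j<k}u_jz^{2(k-j)}$ and $y'_k=\sum_{j<k}\overline{u_j}z^{2(k-j)}$.

The frequencies $\phi'+2\theta$ and $2\phi'$ stay away from $2\pi\mathbb Z$. One summation by parts therefore shows that $y_k'=O(1)$ and that the partial sums of $\sum u_k^2$ are $O(1)$.

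To treat $y_k$, put $\psi_j=T\phi(j/T)-2j\theta$ and $p_j=(e^{i(\psi_{j+1}-\psi_j)}-1)^{-1}$, and write $\nabla x_j=x_j-x_{j-1}$. For $m_j\ge\sqrt T$ we have $\psi_j-\psi_{j+1}\asymp m_j/T$, and
$$p_j=\frac{iT\cos\theta}{m_j}+O(1),\qquad |\nabla^lp_j|\le\frac{CT}{m_j^{l+1}}\quad(l=0,1,2).$$
For any sequence $x_j$ vanishing for $j\le T/2$,
$$\sum_{j<k}x_je^{i\psi_j}=x_{k-1}p_{k-1}e^{i\psi_k}-\sum_{j<k}\nabla(xp)_j\,e^{i\psi_j}.$$
Apply this to $x_j=\alpha(j/T)$, and once more to $\nabla(xp)$. The result is
$$y_k=\frac{iT\cos\theta}{m_k}\,u_k+O\big(1+T^2m_k^{-3}\big)\qquad(m_k\ge\sqrt T).\tag{7.2}$$
For the remaining $O(\sqrt T)$ indices $k<\nu_T$ we have $y_k=O(\sqrt T)$, by (7.2) and $|y_{k+1}|\le|y_k|+C$. Hence
$$\frac1T\sum_{k<\nu_T}(u_k+\overline{u_k})(y_k+y'_k)=i\cos\theta\sum_{m_k\ge\sqrt T}\frac{|u_k|^2+u_k^2}{m_k}+O(1)=\frac i2\cos\theta\,|\alpha(s)|^2\log T+O(1).$$
In the last step we used $|u_k|^2=|\alpha(s)|^2+O(m_k/T)$, and Abel summation for the terms $u_k^2/m_k$.

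Since $|\alpha(s)|^2=4\sin^2\theta\,\chi(s)^2$, we obtain
$$Q_{T/2,\nu_T}\to i\vartheta(\theta),\qquad \vartheta(\theta)=\tfrac12\delta^2\cos\theta\;\chi(2\sin\theta)^2\in[0,\tfrac12].$$
On the other hand, $\nu_{2T}\in[T,2T]$ on $K$. The model coefficients vanish on $[T,2T]$, so $\Gamma_{\nu_{2T}}=\Gamma_T$. By (2.5) and Lemma 8(a),
$$\Gamma_{\nu_{T_j}}\to\Gamma_\infty-\vartheta,\qquad \Gamma_{\nu_{2T_j}}\to\Gamma_\infty\qquad\text{in measure on }K.\tag{7.3}$$

**Conclusion.** By (7.3), neither $e^{i\Gamma_{\nu_t}}$ nor $e^{i\Phi_{\nu_t}}$ converges in measure on any subset of positive measure of the nonempty open set $\{\theta\in K:\vartheta>0\}$. By Theorem 2(c), $W_\pm[\Lambda]$ and $W_\pm[0]$ do not exist.

If (1.1) holds at a point $\theta$, then $D_n(\theta)=z^n(P_n-za_{n-1}P_{n-1})$ converges, because $\Lambda_n(\theta)$ does. By Proposition 6, $e^{i\Phi_{\nu_t}}$ converges in measure on the set where $D_n$ converges. That set therefore meets $\{\vartheta>0\}$ in a null set. ∎
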